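\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mE}{\mathsf{E}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fF}{\mathfrak{F}}

\title{\large\bf ON THE JOINT MOMENTS OF QUADRATIC $L$-FUNCTIONS OVER FUNCTION FIELDS FOR REAL EXPONENTS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hughes, and Assiotis, Keating and Warren, conjectured an asymptotic formula for the joint moments of Hardy's function and its derivative with real exponents. We prove the analogous formula, unconditionally, for hyperelliptic curves of genus $g$ over $\mathbb F_q$, whenever $q$ and $g$ both tend to infinity. No relation between them is assumed, so $q$ may grow arbitrarily slowly. In the same regime we prove the Keating--Snaith formula for all positive real moments of the central values, and the Hughes--Keating--O'Connell formula for all positive real moments of the derivative at the zeros.
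\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{History of the problem}

Given a unitary matrix with eigenvalues $e^{\ii x_1},\dots,e^{\ii x_N}$, put
\[
Z(\theta)=\prod_{j=1}^N 2\sin\frac{\theta-x_j}{2}.
\]
This is the characteristic polynomial on the unit circle, rotated so as to be real. Let $\fF_N(s,h)$ be the mean of $|Z(0)|^{2s-2h}|Z'(0)|^{2h}$ under Haar measure on $\mathbb U(N)$. Confirming a conjecture of Hughes \cite{Hu}, Assiotis, Keating and Warren \cite{AKW} proved that for $s>-\frac12$ and $0\le h<s+\frac12$,
\begin{equation}\label{akw}
\lim_{N\to\infty}\frac{\fF_N(s,h)}{N^{s^2+2h}}=\fF(s,h)=\frac{G(s+1)^2}{G(2s+1)}\,2^{-2h}\,\E|\mathsf X(s)|^{2h}\in(0,\infty).
\end{equation}
Here $G$ is the Barnes function and $\mathsf X(s)$ is the principal value sum of the points of the Hua--Pickrell process. The purpose of (\ref{akw}) is arithmetic. Extending the prediction of Keating and Snaith \cite{KS1}, it leads to the conjecture
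\begin{equation}\label{conj}
\frac1T\int_0^T|\cZ(t)|^{2s-2h}|\cZ'(t)|^{2h}dt\sim \mathsf a(s)\fF(s,h)(\log T)^{s^2+2h}
\end{equation}
for Hardy's function $\cZ$, where $\mathsf a(s)$ is an Euler product. The Riemann hypothesis gives the order of magnitude for $0\le h\le s$ \cite{CH}, but (\ref{conj}) is not known for any non-integer $s$.

We study the problem over function fields. Let $q$ be an odd prime power, and let $\mathcal P_{q,g}$ be the set of monic squarefree $D\in\mathbb F_q[t]$ of degree $2g+1$. Put $\chi_D(f)=(D/f)$. By Weil's theorem, the numerator of the zeta function of the curve $y^2=D(t)$ is
\[
\mathcal L(u,\chi_D)=\sum_{f\text{ monic}}\chi_D(f)u^{\deg f}=\det(1-u\sqrt q\,\Theta_D),\qquad \Theta_D\in USp(2g).
\]
The analogue of Hardy's function is
\[
Z_D(\theta)=e^{-\ii g\theta}\mathcal L(q^{-1/2}e^{\ii\theta},\chi_D).
\]
Up to sign it is the function $Z$ of the matrix $\Theta_D$, and $Z_D(0)=L(\frac12,\chi_D)\ge0$. We write $\E^{\Fr}$ for the average over $D\in\mathcal P_{q,g}$.

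Katz and Sarnak \cite{KaS} showed that $\Theta_D$ equidistributes in $USp(2g)$ when $g$ is fixed and $q\to\infty$. The arithmetic difficulty lies in the opposite regime, where $g$ is arbitrarily large compared with $q$. There the integer moments at the centre were conjectured in \cite{AK}, and the first four were evaluated, see \cite{Fl}. More recently Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW} evaluated the $k$-th moment for every integer $k\ge1$ and every fixed $q\ge q_0(k)$. Wang \cite{Wa} extended this to ratios. He deduced the one-level density for any given Fourier support, once $q$ is large in terms of it.

These results concern rational functions of $\Theta_D$. As far as we know, no asymptotic formula has been proved for a non-integer power of the values on the critical line, unless $q$ is large in terms of $g$.

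\subsection{The main result}

Throughout, $q$ runs over odd prime powers.

\begin{thm}\label{main}
Let $s\ge0$ and $0\le h<s+\frac12$ be real, and let $I\subset(0,\pi)$ be a closed interval of positive length. As $\min(q,g)\to\infty$,
\[
\E^{\Fr}\int_I|Z_D(\theta)|^{2s-2h}|Z_D'(\theta)|^{2h}d\theta\sim\fF(s,h)(2g)^{s^2+2h}\int_I\frac{d\theta}{(2\sin\theta)^{s^2+s}}.
\]
If $h\le s$, then the formula also holds without the integrals, uniformly for $\theta\in I$.
\end{thm}

The same proof gives the formulas predicted in \cite{KS2} and \cite{HKO}.

\begin{thm}\label{second}
Let $k>0$ and $s>0$ be real, and let $I$ be as above. As $\min(q,g)\to\infty$,
\begin{align}
\E^{\Fr}L(\tfrac12,\chi_D)^k&\sim 2^{k^2/2}\frac{G(1+k)\sqrt{\Gamma(1+k)}}{\sqrt{G(1+2k)\Gamma(1+2k)}}\;g^{k(k+1)/2},\label{central}\\
\E^{\Fr}\sum_{\substack{\theta\in I\\ Z_D(\theta)=0}}|Z_D'(\theta)|^{2s}&\sim\frac{G(s+2)^2}{2\pi\, G(2s+3)}(2g)^{(s+1)^2}\int_I\frac{d\theta}{(2\sin\theta)^{s^2+s}}.\label{discrete}
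\end{align}
\end{thm}

In particular, given $\varepsilon>0$ there is $q_0$ such that, for each \emph{fixed} $q\ge q_0$, the two sides agree up to a factor $1\pm\varepsilon$ for all large $g$. This is the form in which Ellenberg, Venkatesh and Westerland \cite{EVW} established the Cohen--Lenstra heuristics over function fields.

\begin{rmk}
We do not prove that the limit $g\to\infty$ exists for fixed $q$, and we give no rate for $q_0(\varepsilon)$. For fixed $q$ one expects an Euler product like $\mathsf a(s)$ on the right. It equals $1+O(1/q)$ and is not resolved by our error term. We also leave out $s<0$, where one curve with a zero of high multiplicity in $I$ makes the integral infinite.
\end{rmk}

\subsection{On the leading order coefficient}

Theorem \ref{main} shows that $\mathsf X(s)$ governs an arithmetic family for every $s\ge0$. The symplectic symmetry of the family enters only through the factor $(2\sin\theta)^{-s^2-s}$. For Haar measure and $h=0$, this factor is contained in the asymptotics of Deift, Its and Krasovsky \cite{DIK}.

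For integer $s$ and real $h$, the constant $\fF(s,h)$ is evaluated in \cite{ABGS}. For example, $\fF(0,h)=2^{-2h}/\cos\pi h$. This reflects a Cauchy law for $Z'/Z$ that holds in great generality, see \cite{NN}, so the substance of Theorem \ref{main} is the range $s>0$.

\subsection{The strategy of proof}

The one deep input is a bound from \cite{BDPW,MPPRW} for the average of an irreducible character $\chi_\lambda$ of $USp(2g)$. It saves $q^{-cg}$ when $|\lambda|\gg g$. It also loses the dimension of the representation, which can be as large as $e^{cg^2}$. So it applies only to special polynomials in the traces, and $|Z|^{2s}$ is not a polynomial at all. Moreover, the moment comes from a set of curves whose density tends to zero, so convergence in law is not enough. We proceed in three steps.

First, we factor $|Z|^{2s}$ into a low frequency part and a function of the nearby zeros, as in the hybrid formulas of \cite{GHK,BF}. We replace the low frequency part by a positive polynomial $W$, using the multiscale method of Soundararajan \cite{So} and Harper \cite{Ha} and truncated exponentials as in \cite{RS}. It then remains to find the local law of the zeros under the weight $W$.

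Second, the moments of this law are averages of $WT$, where $T$ is a product of local linear statistics. Expanding in irreducible characters, as in \cite{Sa,BDPW}, we discard the part of $T$ with $|\lambda|$ large. The key point, Lemma \ref{key}, is that the remaining part is a superposition of exponentials of linear forms in the traces, with mass bounded independently of $g$. It can therefore be compared with its Haar counterpart one prime at a time. The algebra behind this is the Giambelli identity, whose link with determinantal processes is developed in \cite{BOS}.

Third, in Section \ref{sec3} we compare Haar measure on $USp(2g)$ with Haar measure on $\mathbb U(2g)$. The constant is then supplied by (\ref{akw}).

\section{Preliminaries and proof of the main result}

\subsection{Preliminaries on the hyperelliptic ensemble}

We consider three random matrices $\Theta$ of size $N=2g$: the class $\Theta_D$, a Haar element of $USp(2g)$, and a Haar element of $\mathbb U(N)$. The expectations are $\E^{\Fr}$, $\E^{\Sp}$ and $\E^{\U}$. A statement without a superscript holds for all three. In the two symplectic cases the eigenangles are $\pm\theta_1,\dots,\pm\theta_g$.

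We assume $q\ge5$. Constants $c,C$ and implied constants may depend on $s$ and $h$, but never on $q$, $g$ or the angle $\theta$.

For a partition $\lambda$ with at most $g$ rows, let $V_\lambda$ be the corresponding irreducible representation of $USp(2g)$, with character $\chi_\lambda$.

\begin{thm}[\cite{BDPW,MPPRW}]\label{deep}
With $m=\min\big(|\lambda|/4,\ (g-17)/17\big)$, we have
\[
|\E^{\Fr}\chi_\lambda|\le 2\cdot4^g\dim V_\lambda\cdot q^{-m/2}.
\]
\end{thm}

This combines four published facts about the homology $H_k=H_k(\beta_{2g+1},V_\lambda)$ of the braid group.
\begin{itemize}
\item The trace formula and Deligne's bounds give $|\sum_D\chi_\lambda(\Theta_D)|\le q^{2g+1}\sum_kq^{-k/2}\dim H_k$ \cite[\S11.3]{BDPW}.
\item One has $\sum_k\dim H_k\le4^g\dim V_\lambda$ \cite[Lemma 11.3.13]{BDPW}.
\item $H_k$ equals the stable homology for $k\le(g-17)/17$ \cite[Proposition 1.5]{MPPRW}.
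\item The stable homology vanishes for $k<|\lambda|/4$ \cite[Theorem 7.0.2]{BDPW}.
\end{itemize}
We also used $|\mathcal P_{q,g}|=q^{2g+1}(1-1/q)$.

Let $p_n=\operatorname{Tr}\Theta^n$ for $n\neq0$, so that $p_{-n}=p_n$ in the symplectic cases. The \emph{weight} of a monomial $\prod p_{n_i}$ is $\sum|n_i|$. The weight of a polynomial $F$ is the largest weight of its monomials, and $\|F\|_1$ is the sum of the absolute values of its coefficients.

To each ensemble we attach a \emph{model}, with expectation $\mE$, in which $p_{-n}=\overline{p_n}$ and, for $n\ge1$,
\[
p_n=\sqrt n\,\xi_n^{\mathbb C}\ \ (\U),\qquad p_n=\sqrt n\,\xi_n-\mathbf 1_{2\mid n}\ \ (\Sp),\qquad
p_n=-q^{-n/2}\sum_{d\mid n}d\sum_{\deg P=d}X_P^{n/d}\ \ (\Fr).
\]
The $\xi_n^{\mathbb C}$ and $\xi_n$ are independent standard complex and real Gaussians. The $X_P$ are independent and indexed by monic primes. With $|P|=q^{\deg P}$, the variable $X_P$ vanishes with probability $1/(|P|+1)$ and is otherwise a uniform sign.

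\begin{lem}\label{short}
If $F$ has weight at most $N/4$, then $\E F=\mE F+O(\|F\|_1(4/q)^{N/4})$. In the two Haar cases there is no error term.
\end{lem}

\begin{proof}
For Haar measure see \cite{DS,HR}. For $\Theta_D$, the Euler product shows that $p_n$ is given by the formula of the model with $X_P=\chi_D(P)$. So a monomial of weight $m$ is a combination of values $\chi_D(f)$ with $\deg f=m$, and its coefficients have total absolute value $q^{m/2}$. It suffices to show that
\[
\E^{\Fr}\chi_D(f)=\mE X_f+O(4^mq^{(m-N)/2}),
\]
where $X$ is extended multiplicatively. Summing over monic squarefree $D$ of all degrees,
\[
\sum_D\chi_D(f)u^{\deg D}=(1-qu^2)\prod_{P\mid f}(1-u^{2\deg P})^{-1}\sum_{a\text{ monic}}(a/f)u^{\deg a}.
\]
If $f$ is not a square, the last sum is a polynomial of degree less than $m$, and is $O(q^{m/2})$ on $|u|=q^{-1/2}$. If $f$ is a square, it equals $(1-qu)^{-1}\prod_{P\mid f}(1-u^{\deg P})$. Extract the coefficient of $u^{2g+1}$ by moving the contour to $|u|=q^{-1/2}$. For square $f$, the pole at $1/q$ contributes $|\mathcal P_{q,g}|\prod_{P\mid f}(1+1/|P|)^{-1}=|\mathcal P_{q,g}|\,\mE X_f$. The integral over the circle gives the error term.
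\end{proof}

A \emph{linear form} is a finite sum $L=\sum c_np_n$. It is \emph{$\kappa$-bounded} if $|c_n|\le\kappa/|n|$ for all $n$. For a real-valued form $L_0$, let $\mE_{L_0}[\,\cdot\,]=\mE[e^{L_0}\,\cdot\,]/\mE e^{L_0}$.

\begin{lem}\label{model}
(i) If $L_0$ is real and $\kappa$-bounded, then for every real form $L=\sum c_np_n$,
\[
\mE_{L_0}e^L\le\exp\Big(C_\kappa\sum_n\big(|c_n|+|n||c_n|^2\big)\Big).
\]
(ii) If $L$ is complex and $\kappa$-bounded, and $q\ge q_0(\kappa)$, then $\mE^{\Fr}e^L=(1+O_\kappa(1/q))\,\mE^{\Sp}e^L$.
\end{lem}

\begin{proof}
(i) In the Gaussian models the tilt shifts each $p_n$ by $O_\kappa(1)$, and the claim follows. In the arithmetic model,
\[
p_n=-nq^{-n/2}\sum_{\deg P=n}X_P+O(1),
\]
with a deterministic bound on the error. After the tilt the $X_P$ are still independent, and their means are $O_\kappa(|P|^{-1/2})$. There are at most $q^n/n$ primes of degree $n$, so Hoeffding's inequality gives the claim.

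(ii) Write $L=\sum_{n\ge1}\gamma_np_n/n$. Since $X_P$ is symmetric, a prime of degree $d$ contributes to $\mE^{\Fr}e^L$ the factor
\[
1+\frac{\gamma_d^2-\gamma_{2d}}{2|P|}+O_\kappa(|P|^{-2}).
\]
There are $q$ primes of degree $1$, and $q^d/d+O(q^{d/2})$ of degree $d\ge2$. Hence the product is $\exp\big(\sum_d(\gamma_d^2-\gamma_{2d})/2d+O_\kappa(1/q)\big)$. Without the error term, this is $\mE^{\Sp}e^L$.
\end{proof}

\subsection{Preliminaries on the joint moments}

Fix $\theta\in[0,\pi]$. We rescale the eigenangles and extend them periodically to a configuration on $\mathbb R$, counted with multiplicity:
\[
\X=\{N(x_j-\theta+2\pi k):\ 1\le j\le N,\ k\in\mathbb Z\}.
\]

\begin{defn}\label{obs}
An \emph{observable} is one of the following two quantities:
\begin{align*}
\textup{(a)}\quad\Phi&=N^{-2h}\int|Z(\theta+u/N)|^{2s-2h}|Z'(\theta+u/N)|^{2h}\,\nu(du),\\
\textup{(b)}\quad\Phi&=N^{-2s}\sum_{y\in\X}\max(0,1-|y|)\,|Z'(\theta+y/N)|^{2s}.
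\end{align*}
In (a), either $\nu$ is uniform on $[-1,1]$ and $0\le h<s+\frac12$ with $s\ge0$, or $\nu=\delta_0$ and $0\le h\le s$. In (b), $s>0$.
\end{defn}

With $\hat f(\xi)=\int f(y)e^{-\ii\xi y}dy$, Poisson summation gives
\begin{equation}\label{poisson}
S(f):=\sum_{y\in\X}f(y)=\frac{\hat f(0)}{2\pi}+\frac1{2\pi N}\sum_{n\ne0}\hat f(n/N)e^{-\ii n\theta}p_n .
\end{equation}
Fix a smooth even function $\omega$ with values in $[0,1]$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-1,1)$. A \emph{scale} is a number $A\in\{1,2,4,\dots\}$, and the letters $A$ and $B$ always denote scales. Put
\[
Y_A(u)=-\sum_{n\ne0}\omega(An/N)\frac{e^{-\ii n(\theta+u/N)}p_n}{2|n|},\qquad Y_A=Y_A(0).
\]
Let $\ell$ be the function with $\hat\ell(\xi)=-\pi(1-\omega(\xi))/|\xi|$. Then $\ell(y)-\log|y|$ is smooth, and $\ell$ and its derivatives decay rapidly at infinity. By (\ref{poisson}),
\begin{equation}\label{hybrid}
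Z(\theta+u/N)=\pm e^{Y_A(u)}\cZ_A(u),\qquad|\cZ_A(u)|=\exp\sum_{y\in\X}\ell\Big(\frac{y-u}A\Big).
\end{equation}
Here $\cZ_A$ changes sign at each point of $\X$, counted with multiplicity, so it is smooth.

We measure the number of nearby points by
\[
M_A=\sum_{y\in\X}\big(1+(y/A)^2\big)^{-1}.
\]
The sets $\{M_1\le R\}$ are compact in the vague topology on configurations. Call a function of $\X$ \emph{regular} if it is bounded and its restriction to each of these sets is continuous.

A suitable multiple $\Psi$ of $y^{-2}\sin^2(y/2)+(y-\pi)^{-2}\cos^2(y/2)$ majorizes $(1+y^2)^{-1}$, and $\hat\Psi$ is supported in $[-1,1]$. Consider the three real linear forms
\begin{equation}\label{three}
\Delta_A=Y_A-Y_{2A},\qquad AY_A'(0),\qquad S(\Psi(\cdot/A))-\frac{A\hat\Psi(0)}{2\pi}.
\end{equation}
Each is $O(1)$-bounded, has weight at most $N/A$, and has $\|\cdot\|_1\ll1$. All three vanish when $A\ge N$, as does $Y_A$.

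Let $\cE_A$ be the event that all three are at most $A^{3/4}$ in absolute value, and let $\cG_A=\bigcap_{B\ge A}\cE_B$. On $\cE_A$ we have $M_A\le C_0A$, for an absolute constant $C_0$.

\begin{lem}\label{determ}
For each observable $\Phi$ there are a random variable $\Phi^*\ge\Phi$ and regular functions $\Xi_A$, with $0\le\Xi_A\le e^{CA}$, such that on $\cE_A$
\[
\Phi^*\le e^{CA+2sY_A},\qquad|\Phi-e^{2sY_A}\Xi_A|\ll A^{-c}\Phi^*.
\]
The function $\Xi_A$ does not depend on $N$, $\theta$ or the ensemble. Moreover, $Y_A\le Y_B+CB$ on $\cE_B$ whenever $B\ge A$.
\end{lem}

\begin{proof}
The properties of $\ell$ give
\begin{equation}\label{ell}
\ell(y)=\log\min(1,|y|)+O\Big(\frac1{1+y^2}\Big),\qquad\ell'(y)\ll\frac1{|y|(1+y^2)}.
\end{equation}
Hence $Y_A-Y_B=\sum_{y\in\X}\big(\ell(y/B)-\ell(y/A)\big)\le CM_B$, which is the last assertion.

Let $|u|\le1$ and $d(u)=\min(1,\operatorname{dist}(u,\X))$. By (\ref{ell}),
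\begin{equation}\label{local}
|\cZ_A(u)|\le d(u)e^{CM_A},\qquad\Big|\frac{\cZ_A'(u)}{\cZ_A(u)}\Big|\ll\frac{M_A}{d(u)},\qquad\int_{-1}^1\frac{du}{d(u)^{\eta}}\ll_\eta1+M_A\quad(\eta<1).
\end{equation}
Next, $Y_A''(u)=A^{-2}\sum_{y\in\X}m((y-u)/A)$, where $\hat m(\xi)=\pi|\xi|\omega(\xi)$, so that $m(y)\ll(1+y^2)^{-1}$. Therefore, on $\cE_A$,
\begin{equation}\label{slow}
Y_A'(u)\ll A^{-1/4},\qquad Y_A(u)=Y_A+O(A^{-1/4})\qquad(|u|\le1).
\end{equation}

In case (a), take
\[
\Phi^*=\int|Z|^{2s-2h}(|Z|+|Z'|/N)^{2h}\,d\nu,\qquad\Xi_A^0=\int|\cZ_A|^{2s-2h}|\cZ_A'|^{2h}\,d\nu,
\]
where $Z$ and $Z'$ are evaluated at $\theta+u/N$. In case (b), take $\Phi^*=\Phi$ and $\Xi_A^0=\sum_y\max(0,1-|y|)|\cZ_A'(y)|^{2s}$.

Since $2h-2s<1$, the relations (\ref{hybrid}), (\ref{local}) and (\ref{slow}) show that on $\cE_A$ we have $\Phi^*\le e^{CA+2sY_A}$ and $\Xi_A^0\le e^{CA}$. They also give $|\Phi-e^{2sY_A}\Xi_A^0|\ll A^{-c}\Phi^*$. In case (a) with $h>0$, this uses
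\[
\big||a+b|^{2h}-|a|^{2h}\big|\ll|b|^{\min(1,2h)}(1+|a|)^{2h}\qquad(b\ll1),
\]
with $a=Z'/(NZ)$ and $b=-Y_A'(u)$. Put $\Xi_A=\min(\Xi_A^0,e^{CA})$.

It remains to check continuity. Suppose configurations converge vaguely inside $\{M_1\le R\}$. Since $\ell$ decays rapidly, the functions $\cZ_A$ converge in $C^1[-1,1]$, after a choice of signs. This settles case (b), and case (a) with $h\le s$. If $h>s$, the integrands converge almost everywhere, and by (\ref{local}) they are bounded in $L^{r}$ for some $r>1$.
\end{proof}

\subsection{Joint moments via local statistics}

Our normalization is
\[
\fN_A=\mE e^{2sY_A},\qquad\fN=\fN_1.
\]
The form $2sY_A$ is $O(1)$-bounded. By Lemma \ref{model}(i), under any of the tilts $\mE_{2sY_A}$, each form $L$ in (\ref{three}), at any scale, satisfies
\begin{equation}\label{subg}
\mE_{2sY_A}e^{\tau L}\le e^{C(|\tau|+\tau^2)}\quad(\tau\in\mathbb R),\qquad\text{and so}\qquad\|L\|_{L^k}\ll\sqrt k\quad(k\ge1).
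\end{equation}
In particular $\fN_{2A}\asymp\fN_A$. As $\fN_A=1$ for $A\ge N$, it follows that
\begin{equation}\label{norm}
A^{-C}\fN\le\fN_A\le A^C\fN,\qquad\fN_A\ge N^{-C}.
\end{equation}

Let $\exp_K(x)=\sum_{k\le K}x^k/k!$, which is positive on $\mathbb R$ when $K$ is even. With $K_B=2\lceil B^{4/5}\rceil$, define
\[
W_A=\prod_{B\ge A}\exp_{K_B}(2s\Delta_B)=e^{2sY_A}\prod_{B\ge A}(1+\epsilon_B),
\]
where $1+\epsilon_B=e^{-2s\Delta_B}\exp_{K_B}(2s\Delta_B)$. The factors with $B\ge N$ equal $1$.

\begin{lem}\label{harper}
There is a scale $A_0$ such that the following hold for $A,B\ge A_0$.
\begin{itemize}
\item[(i)] $W_A$ has weight at most $N/32$, and $\|W_A\|_1\le N^C$. On $\cG_A$ we have $W_A=e^{2sY_A}(1+O(1/A))$.
\item[(ii)] Under any tilt $\mE_{2sY_{A'}}$, the product of the $1+\epsilon_{B'}$ over any set of scales $B'\ge A$ is $1+O(1/A)$ in $L^4$.
\item[(iii)] $\E W_A\ll\fN_A$ and $\E[W_A\mathbf 1_{\cE_B^c}]\ll\fN_Ae^{-cB\log B}$.
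\item[(iv)] If $0\le F\le e^{C_1B'+2sY_{B'}}$ on $\cE_{B'}$ for every scale $B'\ge A$, then $\E[F\mathbf 1_{\cG_A^c}]\ll_{C_1}e^{-A}\fN$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The weight is at most $\sum_{B\ge A}K_BN/B\ll NA^{-1/5}$. Each of the $O(\log N)$ nontrivial factors has $\|\cdot\|_1\le e^{C}$. Taylor's formula gives
\[
|\epsilon_B|\le e^{4s|\Delta_B|}\,\frac{|2s\Delta_B|^{K_B}}{K_B!},
\]
which is $O(1/B)$ when $|\Delta_B|\le B^{3/4}$.

(ii) With $k=B^{1/2}$, the last display and (\ref{subg}) give
\[
\|\epsilon_B\|_{L^k}\le e^{Ck}\big(C\sqrt{k/K_B}\big)^{K_B}\ll1/B.
\]
Now expand the product and apply H\"older's inequality, noting that $\sum_{B\ge A_0}B^{-1/2}\le\frac14$ if $A_0$ is large.

(iii) The first bound follows from (ii), Lemma \ref{short} and (\ref{norm}). For the second we may assume $B<N$. Let $L$ be one of the forms (\ref{three}) at scale $B$, and let $k=2\lfloor B/16\rfloor$. The polynomial $W_AL^k$ has weight at most $N/4$. By Lemma \ref{short}, part (ii) and (\ref{subg}),
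\[
\E\big[W_A(B^{-3/4}L)^k\big]\ll\fN_A(CB^{-1/4})^k+N^C(CB^{-3/4})^k(4/5)^{N/4}.
\]
By (\ref{norm}) this is $\ll\fN_Ae^{-cB\log B}$. Markov's inequality applies because $W_A\ge0$.

(iv) On $\cG_A^c$, let $B\ge A$ be the largest scale for which $\cE_B$ fails. Then $\cG_{2B}$ holds, so $F\ll e^{2C_1B}W_{2B}$. By (iii) and (\ref{norm}),
\[
\E[F\mathbf 1_{\cG_A^c}]\ll\fN\sum_{B\ge A}B^Ce^{2C_1B-cB\log B}\ll_{C_1}e^{-A}\fN.\qedhere
\]
\end{proof}

\begin{prop}\label{reduction}
For every observable, $\E\Phi\ll\fN$. For $A\ge A_0$,
\[
\E\Phi=\E[W_A\Xi_A]+O(A^{-c}\fN)=\E[e^{2sY_A}\Xi_A]+O(A^{-c}\fN).
\]
In the two Haar cases, $\E e^{2sY_A}=\fN_A(1+O(1/A))$.
\end{prop}

\begin{proof}
By Lemma \ref{determ}, each of $\Phi^*$, $e^{2sY_A}\Xi_A$ and $e^{2sY_A}$ satisfies the hypothesis of Lemma \ref{harper}(iv), with $C_1$ independent of $A$. So their expectations over $\cG_A^c$ are $O(e^{-A}\fN)$. By Lemma \ref{harper}(iii) and the bound $\Xi_A\le e^{CA}$, the same is true of $W_A\Xi_A$ and $W_A$.

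On $\cG_{A_0}$ we have $\Phi^*\ll W_{A_0}$, and hence $\E\Phi^*\ll\fN$. On $\cG_A$, the quantities $\Phi$, $e^{2sY_A}\Xi_A$ and $W_A\Xi_A$ differ by $O(A^{-c}\Phi^*)$. This proves the first two assertions.

Finally, in the Haar cases $\E W_A=\mE W_A=\fN_A(1+O(1/A))$, by Lemmas \ref{short} and \ref{harper}(ii). The last assertion now follows from Lemma \ref{harper}(i) and (\ref{norm}).
\end{proof}

\subsection{Local statistics via symplectic characters}

In this subsection $\Theta\in USp(2g)$ and $g$ is large. We fix Schwartz functions $f_1,\dots,f_r$ with compactly supported Fourier transforms, and let constants depend on them. Write
\[
T=\prod_{i=1}^rS(f_i)=\sum_\lambda c_\lambda\chi_\lambda,\qquad\widetilde T=\sum_\lambda\omega(8|\lambda|/N)\,c_\lambda\chi_\lambda .
\]

\begin{lem}\label{key}
The function $\widetilde T$ is given by a polynomial in the $p_n$ of weight at most $N/8$, with $\|\widetilde T\|_1\le N^C$. As a function of independent real variables $p_1,\dots,p_N$, this polynomial can be written as
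\[
\widetilde T=\int e^{L_t}\,\mathfrak n(dt).
\]
Here the $L_t$ are $2r$-bounded complex linear forms, and $\mathfrak n$ is a complex measure such that
\[
\int\exp\big(k\|\operatorname{Re}L_t\|_1\big)\,|\mathfrak n|(dt)\ll_k1\qquad\text{for every }k\ge0.
\]
\end{lem}

\begin{proof}
Put $\langle x\rangle=1+N\operatorname{dist}(x,\pm\theta+2\pi\mathbb Z)$. We have $S(f)=\sum_{j\le g}\phi(\theta_j)$, where
\[
\phi(x)=\sum_\pm\sum_{k\in\mathbb Z}f\big(N(\pm x-\theta+2\pi k)\big).
\]
This is an even trigonometric polynomial of degree $O(N)$, with $\phi(x)\ll_k\langle x\rangle^{-k}$ for all $k$. Products of such functions have the same properties. Grouping equal indices, we may therefore replace $T$ by
\[
T=\sum_{j_1,\dots,j_r\text{ distinct}}\phi_1(\theta_{j_1})\cdots\phi_r(\theta_{j_r}),
\]
possibly with a smaller $r$.

\emph{Step 1: a determinantal formula.} The functions $e_k(x)=\pi^{-1/2}\sin kx$, $k\ge1$, are orthonormal on $(-\pi,\pi)$. Their span is a free module of rank one over $\mathbb C[\cos x]$. Its quotient by $\prod_j(\cos x-\cos\theta_j)$ has basis $e_1,\dots,e_g$. Define $H_{ab}$, for $a\ge0$ and $0\le b<g$, by the relations
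\[
e_{g+1+a}\equiv\sum_{b}H_{ab}\,e_{g-b}
\]
in the quotient. On odd trigonometric polynomials of degree $O(N)$, reduction to the quotient is the map $F\mapsto\int F(x)\mathcal K(x,\cdot)dx$, where
\[
\mathcal K(x,y)=\sum_{k\le g}e_k(x)e_k(y)+\sum_{a\le CN}\sum_{b<g}H_{ab}\,e_{g+1+a}(x)e_{g-b}(y)
\]
and $C\ge1$ is large enough.

Multiplication by $\phi$ on the quotient has eigenvalues $\phi(\theta_j)$. Taking traces of products of these operators gives
\[
\sum_j\phi_1(\theta_j)\cdots\phi_k(\theta_j)=\int\prod_{i\le k}\phi_i(x_i)\;\mathcal K(x_1,x_2)\cdots\mathcal K(x_k,x_1)\,d\mathbf x,
\]
and likewise for any subset of the $\phi_i$. The indicator that $j_1,\dots,j_r$ are distinct equals $\det(\delta_{j_ij_k})$. Expanding it over permutations, we obtain
\[
T=\int\prod_{i\le r}\phi_i(x_i)\,\det\big[\mathcal K(x_i,x_k)\big]_{i,k\le r}\,d\mathbf x .
\]
Expand this determinant in minors of the two summands of $\mathcal K$. The first summand is $O(N)$, and $\int|\phi_i(x)|\langle x\rangle^kdx\ll_k1/N$. Hence
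\begin{equation}\label{expand}
T=\sum_{d=0}^r\int\sum_{\mathbf a,\mathbf b}\ \prod_{i\le d}e_{g+1+a_i}(x_i)e_{g-b_i}(y_i)\;\det[H_{a_ib_k}]_{i,k\le d}\;\mathfrak m_d(d\mathbf x,d\mathbf y),
\end{equation}
with measures $\mathfrak m_d$ that do not depend on $\Theta$ and satisfy
\begin{equation}\label{mass}
\int\prod_{i\le d}\langle x_i\rangle^k\langle y_i\rangle^k\,d|\mathfrak m_d|\ll_kN^{-d}.
\end{equation}

The minor in (\ref{expand}) vanishes if two of the $a_i$, or two of the $b_i$, coincide. Otherwise it is, up to sign, the factor by which the Weyl denominator $\det[e_k(\theta_j)]_{k,j\le g}$ changes when the rows $g-b_i$ are replaced by the rows $g+1+a_i$. By Weyl's character formula it then equals $\pm\chi_\lambda$, with
\[
|\lambda|=\sum_i(a_i+b_i+1).
\]
So $\widetilde T$ is obtained by inserting the factor $\omega\big(8\sum_i(a_i+b_i+1)/N\big)$ in (\ref{expand}). This factor makes the upper limits on $a_i$ and $b_i$ redundant.

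\emph{Step 2: the generating function of $H_{ab}$.} Let $\Lambda(z)=\det(1-z\Theta)$. We claim that $H_{ab}$ is the coefficient of $z^av^b$ in
\begin{equation}\label{gen}
\mathcal H(z,v)=\frac1{v-z}\Big(1-\frac{1-v^2}{1-zv}\cdot\frac{\Lambda(v)}{\Lambda(z)}\Big).
\end{equation}
Put $v=e^{\ii x}$. Then $\sum_{k\ge1}z^k\sin kx/\sin x=(z+z^{-1}-v-v^{-1})^{-1}$. Its remainder modulo $v^{-g}\Lambda(v)=\prod_j(2\cos x-2\cos\theta_j)$ is
\[
\frac{1-(z/v)^g\Lambda(v)/\Lambda(z)}{z+z^{-1}-v-v^{-1}}.
\]
Multiplying by $v^g(v^{-1}-v)$, we find that $H_{ab}$ is the coefficient of $z^{g+1+a}v^b$ in
\[
\frac{z(1-v^2)\big(v^g-z^g\Lambda(v)/\Lambda(z)\big)}{(v-z)(1-zv)}=z^{g+1}\mathcal H(z,v)+\frac{z(1-v^2)v^g}{(v-z)(1-zv)}-\frac{z^{g+1}}{v-z}.
\]
Expand in the region $|v|<|z|<1$. The second term on the right contains only powers $v^b$ with $b\ge g$. The third contains only powers of $z$ up to $z^g$. This proves the claim.

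Since $\Lambda(z)=\exp(-\sum_{n\ge1}p_nz^n/n)$, formula (\ref{gen}) expresses $H_{ab}$ as a polynomial in the $p_n$ of weight at most $a+b+1$. Each Taylor coefficient of $\Lambda^{\pm1}$ has $\|\cdot\|_1=1$, so $\|H_{ab}\|_1\le(a+b+2)^C$. This proves the first assertion of the lemma. From now on we treat the $p_n$ as independent variables, and we truncate the series for $\log\Lambda$ at $n=N$. This changes none of the $H_{ab}$ that occur in $\widetilde T$.

\emph{Step 3: the integral representation.} Put $z_i=e^{-1/N+\ii\sigma_i}$ and $v_i=e^{-2/N+\ii\tau_i}$. By Cauchy's formula,
\[
\det[H_{a_ib_k}]=\int\det[\mathcal H(z_i,v_k)]\prod_{i\le d}z_i^{-a_i}v_i^{-b_i}\,\frac{d\sigma_i\,d\tau_i}{(2\pi)^2},
\]
and the integral vanishes if some index is negative. Extend the inserted cutoff from the positive orthant to a smooth function of $(\mathbf a,\mathbf b)/N\in\mathbb R^{2d}$, with support and derivatives bounded uniformly in $N$. Write the sines in (\ref{expand}) as exponentials, and sum over $(\mathbf a,\mathbf b)\in\mathbb Z^{2d}$. By Poisson summation this produces $4^d$ kernels, each of size
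\[
\ll_kN^{2d}\prod_{i\le d}\big(1+N\|\sigma_i\pm x_i\|\big)^{-k}\big(1+N\|\tau_i\pm y_i\|\big)^{-k},
\]
where $\|\cdot\|$ denotes the distance to $2\pi\mathbb Z$.

On our circles $|v-z|\gg1/N$ and $|1-zv|\gg1/N$. Also $|1-v^2|\le|1-zv|+|v-z|$. Thus $\mathcal H(z,v)=c_0+c_1\Lambda(v)/\Lambda(z)$, with coefficients $c_0,c_1\ll N$ that do not involve the $p_n$. Expand $\det[\mathcal H(z_i,v_k)]$. The resulting factor $N^d$ is cancelled by (\ref{mass}).

We conclude that $\widetilde T$ is an integral of products of at most $r$ ratios $\Lambda(v)/\Lambda(z)$. Moreover, if $\rho$ denotes the largest of $1$ and the numbers $\langle\sigma_i\rangle,\langle\tau_i\rangle$, then every power of $\rho$ has integral $O(1)$ against the total variation of the measure. Finally,
\[
\log\frac{\Lambda(v)}{\Lambda(z)}=\sum_{n\le N}\frac{z^n-v^n}n\,p_n
\]
is $2$-bounded. Both $\operatorname{Re}z^n$ and $\operatorname{Re}v^n$ equal $\cos n\theta+O(n\rho/N)$. So the real part of this form has
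\[
\|\cdot\|_1\ll\sum_{n\le N}\frac{\min(1,n\rho/N)}n\ll1+\log\rho,
\]
which completes the proof.
\end{proof}

By Lemma \ref{model}(ii), $\fN_A^{\Fr}\sim\fN_A^{\Sp}$ as $q\to\infty$. In the rest of this subsection, $\fN$ stands for either $\fN^{\Fr}$ or $\fN^{\Sp}$, and $o(\cdot)$ refers to $\min(q,g)\to\infty$, uniformly in $\theta\in[0,\pi]$.

\begin{prop}\label{moments}
For fixed $A\ge A_0$, we have $\E^{\Fr}[W_AT]=\E^{\Sp}[W_AT]+o(\fN)$.
\end{prop}

\begin{proof}
\emph{Step 1: the long characters.} For $F=\sum b_\lambda\chi_\lambda$, put $\|F\|_*=\sum|b_\lambda|\dim V_\lambda$. This norm is submultiplicative. Newton's identity
\[
p_n=\sum_{j=1}^n(-1)^{j-1}j\,\operatorname{Tr}\big(\wedge^j\Theta\big)\operatorname{Tr}\big(\operatorname{Sym}^{n-j}\Theta\big)
\]
shows that $\|p_n\|_*/n$ is at most the coefficient of $x^n$ in $\big(\frac{1+x}{1-x}\big)^N$. Hence an $O(1)$-bounded linear form of weight at most $m$ satisfies
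\[
\|L\|_*\ll x^{-m}\Big(\frac{1+x}{1-x}\Big)^N\qquad(0<x<1).
\]
Taking $x=\frac12$ gives $\|T-\widetilde T\|_*\le\|T\|_*\le e^{CN}$. Taking $x=1/(2B)$ gives $\|\Delta_B\|_*\le\exp(CNB^{-1}\log2B)$, and so
\[
\|W_A\|_*\le N^C\exp\Big(CN\sum_BB^{-1/5}\log2B\Big)\le e^{CN}.
\]

Newton's identity also shows that $W_A$ involves only characters $\chi_\mu$ with $|\mu|\le N/32$. On the other hand, $T-\widetilde T$ involves only $\chi_\lambda$ with $|\lambda|\ge N/16$. If $V_\nu\subset V_\lambda\otimes V_\mu$, then by self-duality $V_\lambda\subset V_\nu\otimes V_\mu$, so $|\lambda|\le|\nu|+|\mu|$. Thus $W_A(T-\widetilde T)$ involves only $\chi_\nu$ with $|\nu|\ge N/32$.

Its Haar average is therefore zero. By Theorem \ref{deep}, its average over $D$ is at most $e^{CN}q^{-N/256}$ in absolute value. This is $o(\fN)$, by (\ref{norm}).

\emph{Step 2: the short characters.} The polynomial $W_A\widetilde T$ has weight at most $N/4$, and $\|W_A\widetilde T\|_1\le N^C$. By Lemma \ref{short}, we may pass to the two models at a cost $o(\fN)$. By Lemma \ref{key}, it is then enough to compare the two values of $\mE[W_Ae^{L_t}]$.

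Put $\rho_t=\exp(1+\|\operatorname{Re}L_t\|_1)$. By Lemma \ref{model}(i), $e^{L_t}$ has norm at most $\rho_t^C$ in $L^2(\mE_{2sY_A})$. Fix a scale $B>A$, and let
\[
W_{A,B}=e^{2sY_B}\prod_{A\le B'<B}\exp_{K_{B'}}(2s\Delta_{B'}),\qquad\text{so that}\qquad W_A=W_{A,B}\prod_{B'\ge B}(1+\epsilon_{B'}).
\]
Lemma \ref{harper}(ii) and H\"older's inequality give, in both models,
\[
\mE[W_Ae^{L_t}]=\mE[W_{A,B}e^{L_t}]+O(\fN_A\rho_t^C/B).
\]
Next we use
\[
\exp_K(x)=\frac1{2\pi\ii}\oint_{|w|=1}e^{wx}\sum_{k\le K}w^{-k}\,\frac{dw}w.
\]
It expresses $W_{A,B}e^{L_t}$ as an integral, against a measure of mass $O_B(1)$, of terms $e^{L'}$ with
\[
L'=2sY_B+2s\sum_{A\le B'<B}w_{B'}\Delta_{B'}+L_t.
\]
These forms are $O_B(1)$-bounded. By Lemma \ref{model}(ii) and then (i),
\[
|\mE^{\Fr}e^{L'}-\mE^{\Sp}e^{L'}|\ll_Bq^{-1}\,\mE^{\Sp}e^{\operatorname{Re}L'}\ll_Bq^{-1}\fN_A\rho_t^{C_B}.
\]
Integrating against $|\mathfrak n|$, we obtain
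\[
|\mE^{\Fr}[W_A\widetilde T]-\mE^{\Sp}[W_A\widetilde T]|\ll\fN_A\big(1/B+O_B(1/q)\big).
\]
Let $q\to\infty$, and then $B\to\infty$.
\end{proof}

\begin{thm}\label{compare}
For every observable, $\E^{\Fr}\Phi=\E^{\Sp}\Phi+o(\fN)$ as $\min(q,g)\to\infty$, uniformly in $\theta\in[0,\pi]$.
\end{thm}

\begin{proof}
Fix $A\ge A_0$. Let $\mu^{\Fr}$ and $\mu^{\Sp}$ be the two measures on configurations given by $F\mapsto\E[W_AF(\X)]/\fN_A$. They have bounded mass. Since $M_1\le M_B$, Lemma \ref{harper}(iii) shows that both satisfy
\begin{equation}\label{tail}
\mu(M_1>C_0B)\ll e^{-cB\log B}\qquad(B\ge A_0).
\end{equation}
So all exponential moments of $M_1$ are uniformly bounded.

Let $f$ be a real Schwartz function with $\hat f$ of compact support. Then $|S(f)|\ll_fM_1$. Expanding the exponential and applying Proposition \ref{moments} to each term, we get
\[
\int e^{\ii S(f)}\,d(\mu^{\Fr}-\mu^{\Sp})\to0.
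\]
The functions $e^{\ii S(f)}$ span an algebra of regular functions that contains the constants, is closed under conjugation, and separates configurations with $M_1<\infty$. By the Stone--Weierstrass theorem, $\Xi_A$ can be approximated uniformly on $\{M_1\le R\}$ by a real element of this algebra. After composing that element with a suitable polynomial, we may assume that it is bounded everywhere by $1+\sup\Xi_A$. Together with (\ref{tail}), this gives
\[
\int\Xi_A\,d(\mu^{\Fr}-\mu^{\Sp})\to0.
\]
By Proposition \ref{reduction}, $\limsup|\E^{\Fr}\Phi-\E^{\Sp}\Phi|/\fN\ll A^{-c}$. Let $A\to\infty$.
\end{proof}

\section{Proof of results for the leading order coefficient}\label{sec3}

It remains to evaluate $\E^{\Sp}\Phi$. We first show that, away from $0$ and $\pi$, the two tilted Haar ensembles have the same local limit.

\begin{prop}\label{bulk}
Fix a sufficiently large scale $A$ and a regular function $F$. As $g\to\infty$, uniformly for $\theta$ in a compact subset of $(0,\pi)$,
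\[
\frac{\E^{\Sp}[e^{2sY_A}F]}{\E^{\Sp}e^{2sY_A}}-\frac{\E^{\U}[e^{2sY_A}F]}{\E^{\U}e^{2sY_A}}\to0.
\]
\end{prop}

\begin{proof}
Consider the two tilted laws. By Lemmas \ref{determ} and \ref{harper}(iv) and Proposition \ref{reduction}, the event $\{M_1>C_0B\}\subset\cG_B^c$ has probability $O_A(e^{-B})$ for $B\ge A$. So it is enough to show that $\X$ converges vaguely in law to the same limit in both cases.

Define
\begin{align*}
V(z)&=-s\sum_{k\ge1}\omega(Ak/N)e^{-\ii k\theta}\frac{z^k}k,&n&=N&&(\U),\\
V(z)&=-2s\sum_{k\ge1}\omega(Ak/N)\cos(k\theta)\frac{z^k}k,&n&=N+1&&(\Sp).
\end{align*}
Then $e^{2sY_A}$ is the product of $|e^{V(z)}|^2$ over $z=e^{\ii x_j}$, $j\le N$, in the first case, and over $z=e^{\ii\theta_j}$, $j\le g$, in the second.

Let $K$ be the orthogonal projection of $L^2(dx/2\pi)$ onto $e^V\operatorname{span}(1,z,\dots,z^{n-1})$, where $z=e^{\ii x}$. By Weyl's integration formula, the tilted unitary ensemble is determinantal with kernel $K$. The tilted symplectic ensemble is determinantal on $(0,\pi)$ with kernel $K^\circ(x,y)-K^\circ(x,-y)$. Here $K^\circ$ is the projection onto $|e^V|\operatorname{span}(z^{-g},\dots,z^g)$, which is $K$ conjugated by a function of modulus one. It therefore suffices to prove three things:
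\begin{itemize}
\item $K(x,y)\ll N$;
\item $K(x,y)=o(N)$ when $\|x-y\|$ is bounded below;
\item $N^{-1}K(\theta+u/N,\theta+u'/N)$ has the same limit in both cases.
\end{itemize}
Indeed, the correlation functions then converge boundedly to a common limit, and by Hadamard's inequality so do the Laplace functionals.

Let $\Pi$ be the projection onto the Hardy space $H^2$. Put $\beta=z^ne^{V-\overline V}$, which has modulus one, and $Q=\beta\Pi\overline\beta$. Since $e^VH^2=H^2$, the range of $K$ is $H^2\cap(\beta H^2)^\perp$.

The function $e^{V-\overline V}$ has derivative $O(N/A)$. By Jackson's theorem, it is within $O(1/A)$ of a trigonometric polynomial of degree less than $n$. Hence
\[
\|(1-\Pi)Q\|=\|(1-\Pi)\beta\Pi\|\le\tfrac12
\]
when $A$ is large. The sum of the projections $1-\Pi$ and $Q$ thus vanishes on the range of $K$, and has spectrum in $[\frac12,\frac32]$ on its orthogonal complement. In other words,
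\[
J:=\Pi-Q=K+E,\qquad KE=EK=0,\qquad\|E\|\le\tfrac12.
\]
The kernel of $J$ is explicit:
\begin{equation}\label{J}
J(x,y)=\frac{1-\beta(x)\overline{\beta(y)}}{1-e^{\ii(x-y)}}\ll\frac N{1+N\|x-y\|}.
\end{equation}
We have $J^k=K+E^k$, and in particular $E^2(x,x)\le J^2(x,x)\ll N$. By the Cauchy--Schwarz inequality, for $k\ge2$,
\begin{equation}\label{KJ}
|K(x,y)-J^k(x,y)|\le2^{2-k}\sqrt{E^2(x,x)E^2(y,y)}\ll2^{-k}N .
\end{equation}
Convolving the bound (\ref{J}) with itself gives
\[
J^k(x,y)\ll_k\frac{N\log^{k-1}(2+N\|x-y\|)}{1+N\|x-y\|}.
\]
Together with (\ref{KJ}), this proves the first two claims.

For the third, note that the two choices of $V$ differ by $-s\sum_k\omega(Ak/N)e^{\ii k\theta}z^k/k$. By partial summation, this has bounded derivative for $x$ near $\theta$, because $2\theta$ stays away from $2\pi\mathbb Z$. So in both cases
\[
\frac1NJ\Big(\theta+\frac uN,\theta+\frac{u'}N\Big)\to\frac{1-e^{\ii(\varphi(u)-\varphi(u'))}}{-\ii(u-u')},\qquad\varphi(u)=u-2s\int_0^\infty\omega(A\xi)\frac{\sin\xi u}\xi\,d\xi .
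\]
By (\ref{J}) and dominated convergence, each rescaled $J^k$ has the same limit in both cases. By (\ref{KJ}), so does the rescaled $K$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{second}]
In the Gaussian models,
\begin{align*}
\log\fN_A^{\U}&=s^2\sum_{n\ge1}\frac{\omega(An/N)^2}n,\\
\log\fN_A^{\Sp}&=2s^2\sum_{n\ge1}\frac{\omega(An/N)^2\cos^2n\theta}n+2s\sum_{\substack{n\ge1\\2\mid n}}\frac{\omega(An/N)\cos n\theta}n .
\end{align*}

At $\theta=0$ this gives $\fN^{\Sp}\asymp N^{2s^2+s}$. Take $s=k/2$ and the observable $\Phi=|Z(0)|^{k}$. Keating and Snaith \cite{KS2} proved that $\E^{\Sp}\Phi$ is asymptotic to the right side of (\ref{central}), which has the same order as $\fN^{\Sp}$. So (\ref{central}) follows from Theorem \ref{compare}.

Now let $\theta$ lie in a compact subset of $(0,\pi)$. We have $\fN^{\U}\asymp N^{s^2}$. Since $\sum_{n\ge1}\cos(2n\theta)/n=-\log(2\sin\theta)$, for each fixed $A$ we also have, uniformly in $\theta$,
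\[
\fN_A^{\Sp}/\fN_A^{\U}\to(2\sin\theta)^{-s^2-s}.
\]
Let $m_A$ be the mean of $\Xi_A$ under the tilted law. Proposition \ref{reduction} shows that, in both Haar cases,
\[
\E\Phi=(1+O(1/A))\,\fN_Am_A+O(A^{-c}N^{s^2}),\qquad\E\Phi\ll N^{s^2}.
\]
Hence $\fN_Am_A\ll N^{s^2}$, and the term $O(1/A)$ can be absorbed into the error. By Proposition \ref{bulk}, the two values of $m_A$ differ by $o(1)$. Letting $g\to\infty$ and then $A\to\infty$, we get
\[
\E^{\Sp}\Phi=(2\sin\theta)^{-s^2-s}\,\E^{\U}\Phi+o(N^{s^2}).
\]
Theorem \ref{compare} now gives, as $\min(q,g)\to\infty$ and uniformly in $\theta$,
\begin{equation}\label{final}
\E^{\Fr}\Phi=(2\sin\theta)^{-s^2-s}\,\E^{\U}\Phi+o(N^{s^2}).
\end{equation}

For an observable of type (a), rotation invariance and (\ref{akw}) give
\[
\E^{\U}\Phi=N^{-2h}\fF_N(s,h)\sim\fF(s,h)N^{s^2}.
\]
With $\nu=\delta_0$, formula (\ref{final}) is the pointwise statement of Theorem \ref{main}. Now take $\nu$ uniform, and let $I^-$ and $I^+$ be the interval $I$ shortened and lengthened by $1/N$ at each end. Then
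\[
\int_{I^-}\Phi\,d\theta\le N^{-2h}\int_I|Z|^{2s-2h}|Z'|^{2h}d\theta\le\int_{I^+}\Phi\,d\theta.
\]
Integrating (\ref{final}) completes the proof of Theorem \ref{main}.

For the observable of type (b), the quantity $N^{-1-2s}\sum_{x_j\in I}|Z'(x_j)|^{2s}$ lies between the same two integrals. By rotation invariance and the random matrix theorem of \cite{HKO},
\[
\E^{\U}\Phi=\frac{N^{-2s}}{2\pi}\,\E^{\U}\Big[\frac1N\sum_j|Z'(x_j)|^{2s}\Big]\sim\frac{G(s+2)^2}{2\pi\,G(2s+3)}N^{s^2}.
\]
Integrating (\ref{final}) gives (\ref{discrete}).
\end{proof}

\end{document}
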